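\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dom}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cs}{C^\infty_{c,\sigma}}
\newcommand{\ls}{\lesssim}
\newcommand{\Ri}[1]{\ensuremath{(\mathrm{R}_{#1})}}
\newcommand{\RR}[1]{\ensuremath{(\mathrm{RR}_{#1})}}
\newcommand{\Ka}[1]{\ensuremath{(\mathrm{K}_{#1})}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

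\title[The square root of the Stokes operator]{On the optimal $L^p$-theory of the square root of the Stokes operator on bounded Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $A$ be the Stokes operator on a bounded Lipschitz domain $\Omega\subset\R^d$, $d\ge3$, and let $1<p<\infty$. We show that $\|\nabla u\|_p\le C\|A^{1/2}u\|_p$ holds on all such domains if and only if $\frac{2d}{d+3}\le p\le\frac{2d}{d-1}$, and that the reverse inequality does so if and only if $\max\{\frac32,\frac{2d}{d+5}\}\le p\le\frac{2d}{d-3}$. This gives the optimal range for Tolksdorf's identity $\dom(A_p^{1/2})=W^{1,p}_{0,\sigma}(\Omega)$. In three dimensions we also prove that the Riesz transform $\nabla A^{-1/2}\IP$ is of weak type $(1,1)$, although the Helmholtz projection $\IP$ may be unbounded for $p<3/2$.
\end{abstract}
\maketitle

\section{Introduction}

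This article is concerned with the operator $A$ that governs the Stokes equations
\[
\left\{\begin{aligned}
\partial_tu-\Delta u+\nabla\pi&=f&&\text{in }\Omega,\ t>0,\\
\dv u&=0&&\text{in }\Omega,\ t>0,\\
u&=0&&\text{on }\partial\Omega,\ t>0,
\end{aligned}\right.
\]
where $\Omega\subset\R^d$, $d\ge3$, is a bounded Lipschitz domain. The gradient estimates used in the $L^p$-theory of the Navier--Stokes equations come from comparing $A^{1/2}$ with $\nabla$. This comparison consists of the Riesz transform estimate and its reverse,
\begin{align*}
\Ri p&\qquad\|\nabla A^{-1/2}f\|_p\le C\|f\|_p&&(f\in\Cs(\Omega)),\\
\RR p&\qquad\|A^{1/2}u\|_p\le C\|\nabla u\|_p&&(u\in\Cs(\Omega)).
\end{align*}
We write \Ka p for the statement that the realization $A_p$ on $L^p_\sigma(\Omega)$ is sectorial and invertible and that $\dom(A_p^{1/2})=W^{1,p}_{0,\sigma}(\Omega)$ with equivalent norms.

Building on the resolvent estimates of Shen~\cite{Sh12} and the $H^\infty$-calculus of Kunstmann and Weis~\cite{KW}, Tolksdorf~\cite[Thm.~1.1]{To} proved \Ka p, and hence both inequalities, for
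\begin{equation}\label{old}
\Big|\frac1p-\frac12\Big|<\frac1{2d}+\eps.
\end{equation}
The planar analogue is due to Gabel and Tolksdorf~\cite{GT}. For general Lipschitz domains, the functional calculus in the later works \cite{BG,KT} is subject to the same restriction. Recently, Shen~\cite{Sh26} refined the method of \cite{AGH,GS} and showed for $d=3$ that $A_p$ is sectorial for all $p>3/2-\eps$. He also showed that sectoriality can fail for each $p<3/2$ and $d\ge3$.

We determine the exact ranges of \Ri p, \RR p, and \Ka p. The notation is explained in Section~\ref{S2}, and $1<p<\infty$ throughout.

\begin{theorem}\label{main}
Let $\Omega\subset\R^d$, $d\ge3$, be a bounded Lipschitz domain. There is $\eps>0$ such that
\begin{align*}
\Ri p\text{ holds if}\quad&\frac12-\frac1{2d}-\eps<\frac1p<\frac12+\frac3{2d}+\eps,\\
\RR p\text{ holds if}\quad&\frac12-\frac3{2d}-\eps<\frac1p<\min\Big\{\frac23,\frac12+\frac5{2d}\Big\}+\eps,\\
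\Ka p\text{ holds if}\quad&\frac12-\frac1{2d}-\eps<\frac1p<\min\Big\{\frac23,\frac12+\frac3{2d}\Big\}+\eps.
\end{align*}
\end{theorem}

The first two ranges are larger than \eqref{old} in every dimension, and the third is larger for $d\ge4$. None of the endpoints can be improved.

\begin{theorem}\label{sharp}
Let $d\ge3$. If $p<\frac{2d}{d+3}$ or $p>\frac{2d}{d-1}$, then \Ri p fails on some bounded Lipschitz domain in $\R^d$. If $p<\max\{\frac32,\frac{2d}{d+5}\}$, or if $d\ge4$ and $p>\frac{2d}{d-3}$, then \RR p fails on some such domain. In each of these cases \Ka p fails as well.
\end{theorem}

For $d=3$ the range of \Ri p extends down to $1$, where we have an endpoint estimate.

\begin{theorem}\label{weak}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain. Then
\[
|\{x\in\Omega:|\nabla A^{-1/2}\IP g(x)|>\lambda\}|\le C\lambda^{-1}\|g\|_1\qquad(g\in L^2(\Omega;\mathbb C^3),\ \lambda>0).
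\]
\end{theorem}

For smooth domains, \Ka p holds for all $p$ by work of Giga~\cite{Gi}. For the Dirichlet Laplacian on Lipschitz domains see Jerison and Kenig~\cite{JK95} and Shen~\cite{Sh05}. That a reverse inequality may hold one Sobolev exponent below the Riesz transform estimate was found by Auscher~\cite{Au} for elliptic operators on $\R^d$.

Our proofs do not use the $H^\infty$-calculus. As in \cite{Gi}, we split the resolvent into its whole space part and a boundary corrector. The corrector is estimated through the Neumann problem for the Laplacian, whose role in this context is known from \cite{AGH,GS,Sh26}.

Section~\ref{S2} collects the results that we quote. Theorems~\ref{main} and~\ref{weak} are proved in Section~\ref{S3}, together with necessary and sufficient conditions for a fixed domain (Proposition~\ref{criteria}). Section~\ref{S4} contains the counterexamples.

\section{Notation and preliminary results}\label{S2}

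We write $B_r=B(0,r)$, $\langle\cdot,\cdot\rangle$ for the $L^2$-inner product, and $\cM$ for the Hardy--Littlewood maximal operator. Functions on $\Omega$ are extended by zero. The spaces $L^p_\sigma$ and $W^{1,p}_{0,\sigma}$ are the closures of the set $\Cs(\Omega)$ of solenoidal test fields. They consist of the fields in $L^p(\Omega)$ and $W^{1,p}_0(\Omega)$ that are solenoidal on $\R^d$, and they form complex interpolation scales in $p$, see~\cite[Sec.~2]{MM}.

The Stokes operator $A$ is the self-adjoint operator on $L^2_\sigma$ associated with the form $\langle\nabla u,\nabla v\rangle$ on $V:=W^{1,2}_{0,\sigma}=\dom(A^{1/2})$. It acts as $-\Delta$ on $\Cs(\Omega)$. Functions of $A$ are applied to $\dv F$ by regarding $\dv F$ as a functional on $V$. The operator $A_p$ is the part of $A$ in $L^p_\sigma$ if $p\ge2$ and its closure if $p<2$. The orthogonal projection onto $L^2_\sigma$ is denoted by $\IP$.

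\begin{theorem}[Fabes, Mendez \& Mitrea {\cite[Secs.~11, 12]{FMM}}]\label{FMM}
On each bounded Lipschitz domain, $\IP$ is $L^p$-bounded for $3/2-\eps<p<3+\eps$ and some $\eps>0$. For each $p\notin[3/2,3]$ it is unbounded on some bounded Lipschitz domain in $\R^3$.
\end{theorem}

Call $s\in[2,\infty)$ \emph{admissible} if $\|\nabla A^{-1}\dv F\|_s\le C\|F\|_s$ for all $F\in L^s(\Omega)$. The admissible exponents form an interval.

\begin{theorem}[Brown \& Shen \cite{BS}, Mitrea \& Wright {\cite[Thm.~10.6.2]{MW}}]\label{MW}
Each bounded Lipschitz domain has an admissible exponent $s>2d/(d-1)$.
\end{theorem}

The next statement is the homotopy formula of \cite[Sec.~4]{CM} for closed $(d-1)$-forms.

\begin{theorem}[Costabel \& McIntosh]\label{CM}
There are linear operators $\mathcal P$ and $\mathcal L$, independent of $p$, with $f=\dv\mathcal Pf+\mathcal Lf$ for $f\in L^p_\sigma$. The matrix field $\mathcal Pf$ is antisymmetric, and $\mathcal P$ is bounded from $L^p_\sigma$ to $W^{1,p}_0$ and from $W^{1,p}_{0,\sigma}$ to $W^{2,p}_0$. The operator $\mathcal L$ maps $L^p_\sigma$ continuously into the smooth solenoidal fields on $\R^d$ supported in $\overline\Omega$.
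\end{theorem}

\begin{theorem}[Acosta, Dur\'an \& Muschietti \cite{ADM}]\label{Bog}
Let $D$ be a bounded John domain and let $g\in L^p(D)$ have mean zero. Then $g=\dv b$ with $b\in W^{1,p}_0(D)$ and $\|\nabla b\|_p\le C\|g\|_p$, where $C$ depends only on $p$, the dimension, and the John constant.
\end{theorem}

By duality, $\|\pi-\fint_D\pi\|_{L^p(D)}$ is controlled by the $W^{-1,p}(D)$-norm of $\nabla\pi$, and $\Cs(D)$ is dense in the solenoidal part of $H^1_0(D)$. If $D$ is Lipschitz and $g\in H^1_0(D)$, Bogovski\u\i's operator gives $b\in H^2_0(D)$, see~\cite{CM}. By a \emph{solenoidal cut-off} of $u$ we mean $\chi u-b$, where $\chi$ is a cut-off function and $\dv b=\nabla\chi\cdot u$.

Finally, let $\delta=\dist(\cdot,\partial\Omega)$ on $\R^d$. For $0<t\le t_0$, with $t_0=t_0(\Omega)$ small, put $\Sigma_t=\{\delta<t\}$ and $\omega=1+\delta/t$. With $Q$ running through a grid of cubes of side $t$, define
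\[
\|h\|_{q,s}=\Big(\sum_Q|Q|\Big(\fint_Q|h|^s\Big)^{q/s}\Big)^{1/q},
\]
so that $\|h\|_{q,q}=\|h\|_q$. Since $\fint_Q(\delta/t)^{-1/2}\le C$, H\"older's inequality gives
\begin{equation}\label{holder}
\|(\delta/t)^{-\gamma}h\|_{q,s}\ls\|h\|_{q,r}\qquad\text{if $s<r$ and $\gamma=\gamma(s,r)>0$ is small.}
\end{equation}

\section{Estimates for the square root}\label{S3}

Fix $\theta\in(0,\pi)$, and let $|\zeta|=1$ and $|\arg\zeta|\le\theta$. Put
\[
\fa_t(u,v)=\zeta\langle u,v\rangle+t^2\langle\nabla u,\nabla v\rangle,\qquad[u]=(|u|^2+t^2|\nabla u|^2)^{1/2}.
\]
For $h=(f,F)\in L^2$ let $\cS_th=(u,t\nabla u)$, where $u\in V$ solves $\fa_t(u,v)=\langle f,v\rangle+\langle F,t\nabla v\rangle$ for all $v\in V$. These operators are uniformly bounded on $L^2$, and taking adjoints replaces $\zeta$ by $\bar\zeta$. All constants below are independent of $t$ and $\zeta$.

\subsection{The boundary corrector}

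We call $u$ a \emph{null solution} in an open set if $\fa_t(u,v)=0$ for all $v\in V$ supported in that set. The next lemma uses the compactness method of Avellaneda and Lin~\cite{AL}.

\begin{lemma}\label{decay}
There is $\alpha\in(0,1)$ such that the following holds for $u\in V$, $x\in\R^d$, and $t\le R\le2\diam\Omega$.
\begin{enumerate}
\item If $u$ is a null solution in $B(x,R)$, then $\int_{B(x,t)}[u]^2\ls(t/R)^{d-2+3\alpha}\int_{B(x,R)}[u]^2$.
\item If $u$ is a null solution outside $\overline{B(x,R)}$, then $\int_{\Sigma_t\setminus B(x,3R)}[u]^2\ls(t/R)^{1-\alpha}\int_{B(x,R)^c}[u]^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that there are $\alpha,C_0,r_0>0$ with the following property. For each $\tau\in(0,1/4)$ there is $N$ such that null solutions in $B(y,r)$ with $Nt\le r\le r_0$ satisfy
\begin{equation}\label{step}
\int_{B(y,\tau r)}[u]^2\le C_0\tau^{d-2+4\alpha}\int_{B(y,r)}[u]^2,\qquad
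\int_{\Sigma_{\tau r}\cap B(y,r/2)}[u]^2\le C_0\tau\int_{B(y,r)}[u]^2.
\end{equation}
Consider a sequence of null solutions $u_k$, rescaled to $B_1$, with $t_k\to0$ and $\int_{B_1}[u_k]^2=1$. After rotations, the rescaled domains agree in $B_1$ with epigraphs of uniformly Lipschitz functions. Along a subsequence these converge to an epigraph $\Gamma$, while $\zeta_k\to\zeta$ and $u_k\rightharpoonup u$ in $L^2(B_1)$. The limit is solenoidal in $B_1$, vanishes off $\Gamma$, and is curl free in $\Gamma\cap B_1$. So locally $u=\nabla h$, where $h$ is harmonic with zero Neumann data on $\partial\Gamma$.

The field $|u|$ satisfies both inequalities in \eqref{step} with constants depending only on the Lipschitz character. The first is the De Giorgi--Nash estimate, after flattening and even reflection. The second follows from the bound $\|(\nabla h)^*\|_{L^2(\partial D)}\ls\|\partial_\nu h\|_{L^2(\partial D)}$ for the nontangential maximal function~\cite{JK81}, applied on coordinate cylinders $D$ and averaged over their size.

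The claim thus follows by contradiction once we know that $u_k\to u$ and $t_k\nabla u_k\to0$ in $L^2_{\rm loc}(B_1)$. Let $\chi\ge0$ be supported in a small coordinate cylinder or interior ball, and let $\chi u_k-b_k$ be a solenoidal cut-off there. The $b_k$ are bounded in $H^1$, so we may assume $b_k\to b$ in $L^2$. Testing the equation gives
\[
\zeta_k\int\chi|u_k|^2+t_k^2\int\chi|\nabla u_k|^2=\zeta_k\langle u_k,b_k\rangle+O(t_k)\to\zeta\langle u,b\rangle=\zeta\int\chi|u|^2.
\]
The last equality holds because $\chi u-b$ is solenoidal and vanishes off $\Gamma$, and so is orthogonal to $\nabla h$. Hence $\zeta\int\chi|u_k-u|^2+t_k^2\int\chi|\nabla u_k|^2\to0$. Since $|\arg\zeta|<\pi$, both terms tend to zero.

Now fix $\tau$ small. Iterating the first inequality in \eqref{step} gives (1). For (2), let $E_r$ be the integral of $[u]^2$ over $\Sigma_r\setminus B(x,3R-3r)$. Covering by balls $B(y,r/2)$ with $y\in\partial\Omega$ and bounded overlap, we get $E_{\tau r}\le CC_0\tau E_r\le\tau^{1-\alpha}E_r$ for $Nt\le r\le\min\{r_0,R/2\}$. Iteration gives (2).
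\end{proof}

\begin{lemma}\label{local}
If $s$ is admissible and $t\le t_0$, then for all $x$
\[
\Big(\fint_{B(x,t)}|\cS_th|^s\Big)^{1/s}\ls\Big(\fint_{B(x,Ct)}|\cS_th|^2\Big)^{1/2}+\Big(\fint_{B(x,Ct)}|h|^s\Big)^{1/s}.
\]
\end{lemma}

\begin{proof}
Dilate so that $t=1$, which does not affect the admissibility constant. It suffices to pass from an exponent $\sigma\ge2$ to $\sigma_1\le s$ with $0<1/\sigma-1/\sigma_1\le1/d$. On a coordinate cylinder or ball $D$ of size comparable to one, $\zeta u-\Delta u+\nabla\pi=f-\dv F$ and
\[
\|\pi\|_{L^\sigma(D)}+\|u\|_{L^{\sigma_1}(D)}\ls I:=\|[u]\|_{L^\sigma(D)}+\|h\|_{L^s(D)}.
\]
A solenoidal cut-off $\tilde u$ of $u$ in $D$ therefore satisfies $A\tilde u=f_1+\dv F_1$, with data supported in $D$ and $\|f_1\|_\sigma+\|F_1\|_{\sigma_1}\ls I$. Since $\sigma_1'<d$, Sobolev's inequality gives $|\langle f_1,v\rangle|\ls I\|\nabla v\|_{\sigma_1'}$. So $f_1$ is also the divergence of a field of $L^{\sigma_1}$-norm $\ls I$, and admissibility yields $\|\nabla\tilde u\|_{\sigma_1}\ls I$.
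\end{proof}

\begin{proposition}\label{layer}
Let $t\le t_0$ and let $h$ be supported in $\Sigma_t$. Then
\begin{equation}\label{kernel}
\Big(\fint_{B(x,t)}|\cS_th|^2\Big)^{1/2}\ls\sum_{j\ge0}2^{-j\alpha}\Big(\frac1{2^{j(d-1)}t^d}\int_{B(x,2^jt)}|h|^2\Big)^{1/2}.
\end{equation}
If $s$ is admissible, $2<q<\infty$, and $\beta=\alpha(1-2/q)$, then $\|\omega^\beta\cS_th\|_{q,s}\ls\|h\|_{q,s}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{decay}(1) and duality, $1_{B(x,R)^c}\cS_t^*1_{B(x,t)}$ has norm $\ls(t/R)^{(d-2+3\alpha)/2}$ on $L^2$. Applying Lemma~\ref{decay}(2) and dualizing again, we find
\[
\|1_{B(x,t)}\cS_t1_{\Sigma_t\setminus B(x,3R)}\|_{L^2\to L^2}\ls(t/R)^{\frac{d-1}2+\alpha}.
\]
A decomposition of $h$ into dyadic annuli gives \eqref{kernel}. The set $\Sigma_t\cap B(x,2^jt)$ meets $O(2^{j(d-1)})$ grid cubes, and it is empty if $2^j<\delta(x)/t-1$. Thus $\|\omega^\alpha\cS_th\|_{\infty,2}\ls\|h\|_{\infty,2}$. Interpolation with the $L^2$-bound proves the last assertion for $s=2$, and Lemma~\ref{local} gives the general case.
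\end{proof}

Let $\Psi_t\in H^2_{\rm loc}(\R^d)$ be antisymmetric. Its \emph{corrector} is the field $w_t\in H^1(\Omega)$ with $w_t+\dv\Psi_t\in V$ and $\fa_t(w_t,v)=0$ for all $v\in V$. Choose $\chi_t\in C_c^\infty(\Sigma_t)$ equal to one on $\Sigma_{t/2}$ with $|\nabla^j\chi_t|\ls t^{-j}$, and put $z_t=\dv(\chi_t\Psi_t)$. By antisymmetry $z_t$ is solenoidal. Hence $w_t+z_t\in V$, and in $\Omega$
\begin{equation}\label{corr}
(w_t,t\nabla w_t)=\cS_t(\zeta z_t,t\nabla z_t)-(z_t,t\nabla z_t).
\end{equation}

\begin{lemma}\label{sum}
Let $s$ be admissible, $s<q<\infty$, and $H\in L^q(\R^d)$. Suppose that
\begin{equation}\label{major}
t^{-1}|\Psi_t|+|\nabla\Psi_t|+t|\nabla^2\Psi_t|\le H\quad\text{on }\Sigma_t\qquad(0<t\le t_0).
\end{equation}
Then $a(t):=\|\omega^\beta[w_t]\|_{q,s}$ satisfies $\sup_ta(t)^q+\int_0^{t_0}a(t)^q\frac{dt}t\ls\|H\|_q^q$.
\end{lemma}

\begin{proof}
By \eqref{corr}, Proposition~\ref{layer}, and \eqref{holder}, we have $a(t)\ls\|1_{\Sigma_t}H\|_{q,s}\ls\|1_{\Sigma_t}(\delta/t)^\gamma H\|_q$. Now use Fubini's theorem and $\int_\delta^\infty(\delta/t)^{\gamma q}\frac{dt}t=\frac1{\gamma q}$.
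\end{proof}

\subsection{The two inequalities}

Write $R_t=(\zeta+t^2A)^{-1}$, and $R_t^0=(\zeta-t^2\Delta)^{-1}$ on $\R^d$. Let $m_t=\min\{\delta/t,t/\delta\}^\gamma$ with $\gamma>0$ small. Then $\int_0^\infty m_t^p\frac{dt}t\le C$ pointwise, for every $p$.

\begin{proposition}\label{core}
Let $s$ be admissible and $2<q<\infty$.
\begin{enumerate}
\item If $1/q>1/s-1/d$, then $\|A^{-1/2}\dv F\|_q\ls\|F\|_q$ for $F\in L^q(\Omega)$, and $A_q$ is invertible and sectorial of angle zero.
\item If $1/q>1/s-2/d$, then $|\langle f,A^{1/2}v\rangle|\ls\|f\|_q\|\nabla v\|_{q'}$ for $f\in L^q_\sigma$ and $v\in V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Decreasing $s$ if necessary, we assume $s<q$. For $t\ge t_0$ the field $u=R_t\dv F$ satisfies $\|\nabla u\|_2\ls t^{-2}\|F\|_2$ and $Au=t^{-2}(\dv F-\zeta u)$. Finitely many applications of admissibility and Sobolev's inequality give
\begin{equation}\label{large}
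\|\nabla R_t\dv F\|_s\ls t^{-2}\|F\|_s,\qquad\|\nabla R_tf\|_s\ls t^{-2}\|f\|_s\qquad(t\ge t_0).
\end{equation}

\emph{Step 1: the bound for $A^{-1/2}\dv$.} Put $g=\dv F$ on $\R^d$, $G_{ij}=\Delta^{-1}(\partial_jg_i-\partial_ig_j)$, and $\tilde G=\nabla^2\Delta^{-1}G$. Both $G$ and $\tilde G$ are Calder\'on--Zygmund transforms of $F$, and $\dv G-g$ is a gradient. With $\Psi_t=tR_t^0G$ we thus have
\begin{equation}\label{split}
tR_t\dv F=\dv\Psi_t+w_t,\qquad t\nabla^2\Psi_t=\zeta R_t^0\tilde G-\tilde G.
\end{equation}
So \eqref{major} holds with $H=C\cM(|G|+|\tilde G|)$. Choose $r\in(q,\infty)$ with $1/r>1/s-1/d$. Sobolev's inequality at scale $t$ gives
\begin{equation}\label{sob}
\|\omega^\beta w_t\|_{q,r}\ls a(t).
\end{equation}
By \eqref{holder}, $\|w_t/m_t\|_q\ls a(t)$. In particular, $tR_t\dv$ is uniformly bounded on $L^q$. H\"older's inequality in $t$ and Lemma~\ref{sum} yield
\[
\Big\|\int_0^{t_0}w_t\frac{dt}t\Big\|_q^q\ls\int_0^{t_0}\|w_t/m_t\|_q^q\frac{dt}t\ls\|F\|_q^q.
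\]
Take $\zeta=1$, so that $A^{-1/2}=\frac2\pi\int_0^\infty R_t\,dt$. The map $G\mapsto\int_0^{t_0}\dv\Psi_t\frac{dt}t$ has the Mikhlin symbol $i\xi|\xi|^{-1}\arctan(t_0|\xi|)$, and the integral over $t\ge t_0$ is controlled by \eqref{large}. This proves the bound.

\emph{Step 2: sectoriality.} For $f\in L^q_\sigma$ put $\Phi=\mathcal Pf$ and $\Psi_t=R^0_t\Phi$. If $x\in\Sigma_t$, then $\delta(y)\le t+|x-y|$ for all $y$. As the kernel of $R_t^0$ decays exponentially, \eqref{major} holds with $H=C\cM(|\Phi|/\delta+|\nabla\Phi|)$. Hardy's inequality gives $\|H\|_q\ls\|f\|_q$. We have
\begin{equation}\label{split2}
R_t\dv\Phi=R_t^0\dv\Phi+w_t,
\end{equation}
and $\|w_t\|_q\ls\|f\|_q$ by \eqref{sob}. For $g=\mathcal Lf$ we use $\zeta R_tg=g+t^2R_t\dv\nabla g$ and Step~1. Together with \eqref{large} this gives $\|(\lambda+A)^{-1}f\|_q\ls(1+|\lambda|)^{-1}\|f\|_q$ for $|\arg\lambda|\le\theta$, which completes (1).

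\emph{Step 3: proof of \textup{(2)}.} Let $\zeta=1$ and $p=q'$. Choose $r\in(2,\infty)$ with $1/s-1/d<1/r<1/q+1/d$, so that $W^{1,s}\subset L^r$ and $W^{1,p}\subset L^{r'}$ locally. By (1), the field $A^{1/2}\mathcal Lf=-A^{-1/2}\dv\nabla\mathcal Lf$ has $L^r$-norm $\ls\|f\|_q$. Also $\|A^{1/2}\mathcal Lv\|_2\ls\|v\|_p$. We may therefore replace $f$ by $\dv\Phi$ and $v$ by $\dv\Xi$, where $\Xi=\mathcal Pv$. By Hardy's inequality,
\[
H':=\delta^{-2}|\Xi|+\delta^{-1}|\nabla\Xi|+|\nabla^2\Xi|\quad\text{satisfies}\quad\|H'\|_p\ls\|\nabla v\|_p.
\]
We start from
\[
\langle f,A^{1/2}v\rangle=\frac2\pi\int_0^\infty\langle f-R_tf,v\rangle\frac{dt}{t^2}.
\]
The part $t\ge t_0$ is controlled by \eqref{large}. For $t<t_0$ insert \eqref{split2}. The whole space part has the symbol $|\xi|\arctan(t_0|\xi|)$ and is bounded by $C\|f\|_q\|\nabla v\|_p$. It remains to estimate $\langle w_t,v\rangle$, where $w_t$ and $a(t)$ are those of Step~2. Note that Lemma~\ref{sum} only requires $s<q$.

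Split $v=v_1+v_2$ with $v_1=\dv(\chi_t\Xi)$. Then $v_i\in V$ and $|v_i|/\delta+|\nabla v_i|\ls H'$. The field $\phi=(\delta/t)^\gamma v_1$ satisfies $[\phi]\ls tm_tH'$. By \eqref{holder}, \eqref{sob} with an exponent slightly larger than $r$, and Sobolev's inequality on cubes,
\[
|\langle w_t,v_1\rangle|\le\|(\delta/t)^{-\gamma}w_t\|_{q,r}\|\phi\|_{p,r'}\ls t\,a(t)\|m_tH'\|_p.
\]
The field $v_2$ is supported in $\{\delta\ge t/2\}$. Since $w_t$ is a null solution, interior regularity bounds the $L^q$-norm of $\omega^\beta t\nabla w_t$ on this set by $Ca(t)$. For $\gamma\le\beta$ we obtain
\[
|\langle w_t,v_2\rangle|=t^2|\langle\nabla w_t,\nabla v_2\rangle|\ls t\,a(t)\|m_tH'\|_p.
\]
Finally, $\int_0^{t_0}a(t)\|m_tH'\|_p\frac{dt}t\ls\|H\|_q\|H'\|_p$ by H\"older's inequality and Lemma~\ref{sum}.
\end{proof}

\begin{proposition}\label{criteria}
Let $\Omega$ be a bounded Lipschitz domain.
\begin{enumerate}
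\item For $p>2$, each of \Ri p and \Ka p holds if and only if $p$ is admissible.
\item Let $p<2$ and $1/p'>1/s-1/d$ for an admissible $s$. Then $\nabla A^{-1/2}\IP$ is $L^p$-bounded. Each of \RR p and \Ka p holds if and only if $\IP$ is $L^p$-bounded.
\end{enumerate}
\end{proposition}

\begin{proof}
If $A_p$ is sectorial and invertible, then $A_p^{\pm1/2}=A^{\pm1/2}$ on $\Cs(\Omega)$ by the resolvent formulas. By density and closedness, \Ka p is then equivalent to \Ri p and \RR p together.

(1) Let $p$ be admissible. Proposition~\ref{core}(1) gives sectoriality, and also \RR p because $A^{1/2}u=-A^{-1/2}\dv\nabla u$. By Proposition~\ref{core}(2) and the Hahn--Banach theorem, $A^{1/2}f=\dv F$ on $V$ with $\|F\|_p\ls\|f\|_p$. So $A^{-1/2}f=A^{-1}\dv F$, and \Ri p follows.

Conversely, \Ri p implies \Ri q for $2\le q\le p$ by interpolation. If $s$ is admissible, $s<q\le p$, and $1/q>1/s-1/d$, then $\nabla A^{-1}\dv=\nabla A^{-1/2}\circ A^{-1/2}\dv$ is bounded on $L^q$. Finitely many steps lead from $2$ to $p$.

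(2) The first assertion is dual to Proposition~\ref{core}(1). If $\IP$ is $L^p$-bounded, then $(L^p_\sigma)^*=L^{p'}_\sigma$, and sectoriality, invertibility, and \RR p follow from Proposition~\ref{core} by duality. Conversely, \RR p extends to $V$ and gives
\begin{equation}\label{helm}
\|\IP g\|_p\ls\|\nabla A^{-1/2}\IP g\|_p\ls\|g\|_p.\qedhere
\end{equation}
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorem~\ref{main}]
By Theorem~\ref{MW}, the exponent $s$ with $\frac1s=\frac12-\frac1{2d}-\eps$ is admissible for small $\eps$. The statements on \Ri p and \Ka p follow from Proposition~\ref{criteria} and Theorem~\ref{FMM}. For $p>2$, \RR p follows from Proposition~\ref{core}(1) with $F=\nabla u$. For $p<2$, apply Proposition~\ref{core}(2) to $f=\IP g$ with $g\in L^{p'}$, and use Theorem~\ref{FMM}.
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorem~\ref{weak}]
Fix an admissible $s>3$. Let $\zeta=1$, $\|F\|_{L^\infty(\Omega)}\le1$, and $x\in\Omega$, and use \eqref{split}. Now $G$ and $\tilde G$ are bounded in BMO. Subtract the constant $\Psi_t(x)$ from $\Psi_t$, which does not change $w_t$. The $L^s$-mean of the left-hand side of \eqref{major} over any ball $B(y,t)$ is then $\ls\log(2+|x-y|/t)$. From \eqref{corr}, \eqref{kernel}, and Lemma~\ref{local} we get
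\[
\Big(\fint_{B(x,2t)}[w_t]^s\Big)^{1/s}\ls\omega(x)^{-\alpha/2}\qquad(t\le t_0).
\]
Morrey's inequality gives $|w_t(x)|\ls(t/\delta(x))^{\alpha/2}$ for $t\le\delta(x)$. Since $R_t\dv F$ vanishes on $\partial\Omega$, it also gives $|tR_t\dv F(x)|\ls(\delta(x)/t)^{1-3/s}$ for $\delta(x)\le t\le t_0$. Put $\delta_0=\min\{\delta,t_0\}$ and
\[
T_0F(x)=\frac2\pi\int_0^{\delta_0(x)}\dv\Psi_t(x)\frac{dt}t.
\]
These bounds and \eqref{large} show that $A^{-1/2}\dv-T_0$ is bounded on $L^\infty(\Omega)$. Its adjoint is thus $L^1$-bounded, and it remains to show that $T_0^*$ is of weak type $(1,1)$.

We have $\dv\Psi_t=k_t*F$, where $k_t=t^{-3}k(\cdot/t)$ and $\hat k=m(\xi)|\xi|(1+|\xi|^2)^{-1}$ with $m$ smooth and homogeneous of degree zero. Standard symbol estimates give $|k(x)|+|x||\nabla k(x)|\ls|x|^{-2}(1+|x|)^{-2}$. The kernel of $\frac\pi2-\arctan|\xi|$ has the same majorant. Hence $|T_0F|\ls\cM(m(D)F)$, and $T_0$ is bounded on $L^2(\R^3)$. Since $\delta_0$ is Lipschitz, the $x$-gradient of the kernel of $T_0$ is at most
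\[
\int_0^\infty|\nabla k_t(x-y)|\frac{dt}t+\sup_{t>0}t^{-1}|k_t(x-y)|\ls|x-y|^{-4}.
\]
So the Calder\'on--Zygmund theorem applies to $T_0^*$.
\end{proof}

\section{Optimality of the ranges}\label{S4}

The exponent $3/2$ comes from the Helmholtz projection. The other four endpoints come from one family of domains, carrying stationary flows that behave almost like $|x|^{(3-d)/2}$. We first construct an obstacle in $\R^n$, $n=d-1$, that focuses a uniform flow into a small ball. Then we repeat it on all scales and add a variable to obtain a Lipschitz graph.

\subsection{Flows past obstacles}

For an open set $G$, let $X(G,B_R)$ be the space of solenoidal $u\in H^1(B_R)$ such that $\Delta u$ is a gradient $\nabla\pi$ in $G\cap B_R$ and $\chi u\in H^1_0(G)$ for all $\chi\in C_c^\infty(B_R)$.

We say that $G$ satisfies (J) at radius $r$, with constant $\Lambda$, if there is a point $z$ with $\dist(z,G^c)\ge r/\Lambda$ to which each $x\in G\cap B_r$ is joined by a unit speed curve $\gamma$ of length at most $\Lambda r$, with $\gamma(0)=x$ and $\dist(\gamma(\tau),G^c)\ge\tau/\Lambda$. If $G\cap B_r=\emptyset$, nothing is required. The balls about the points $y$ of these curves with radii $\min\{r,\dist(y,G^c)\}$ form a John domain between $G\cap B_r$ and $G\cap B_{(\Lambda+2)r}$, whose constant depends only on $\Lambda$. Put $\mu=1/(2\Lambda+4)$.

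We write $G_j\to G$ if the following three conditions hold. There is a closed set $Z$ of zero capacity such that each compact subset of $G\setminus Z$ lies in $G_j$ for large $j$. Almost every point of $G^c$ lies in only finitely many $G_j$. Every $H^1$-function vanishing a.e.\ on $G^c$ belongs to $H^1_0(G)$.

\begin{lemma}\label{compact}
Let $G_j\to G$, where the $G_j$ satisfy \textup{(J)} at radius $2\mu$ with constant $\Lambda$. Every bounded sequence $u_j\in X(G_j,B_1)$ has a subsequence that converges weakly in $H^1(B_1)$ and strongly in $H^1(B_\mu)$. The limit lies in $X(G,B_\mu)$, and in $X(G,B_1)$ if $Z=\emptyset$.
\end{lemma}

\begin{proof}
By Theorem~\ref{Bog}, suitably normalized pressures $\pi_j$ are bounded in $L^2(G_j\cap B_{2\mu})$. Weak limits $u,\pi$ solve the Stokes system in $(G\setminus Z)\cap B_{2\mu}$, and also across $Z$ since $Z$ has zero capacity. For $\chi\in C_c^\infty(B_{2\mu})$,
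\[
\int\chi|\nabla u_j|^2=\int\pi_j\,\bar u_j\cdot\nabla\chi-\int\nabla u_j:(\bar u_j\otimes\nabla\chi),
\]
and the same identity holds for $u$. The right-hand sides converge by Rellich's theorem, which gives strong convergence. If $Z=\emptyset$, we can also pass to the limit against every field in $\Cs(G\cap B_1)$.
\end{proof}

Let $n\ge3$ and let $K\subset\R^n$ be compact. Denote by $\cV(K)$ the completion of $\Cs(K^c)$ in the norm $\|\nabla v\|_2$. For a vector $e$, take a smooth solenoidal field $e^\sharp$ that vanishes near $K$ and equals $e$ near infinity. The \emph{flow past $K$} is the minimizer $W_e^K$ of the Dirichlet integral in $e^\sharp+\cV(K)$. It satisfies $\|\nabla W_e^K\|_2\le C|e|$ with $C=C(n,\diam K)$. Past the unit ball, the classical explicit solution has the pressure $-p_n\,e\cdot x/|x|^n$ with $p_n=n(n-2)/(n-1)$. For $e=e_n$ its gradient vanishes at $-e_n$, by axial symmetry and incompressibility.

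For solenoidal $u\in H^1(B_R)$ put $\|u\|_{(R)}^2=\fint_{B_R}(|u|^2+R^2|\nabla u|^2)$. Let $Eu=h(0)$, where $h$ is the Stokes flow in $B_R$ with the boundary values of $u$. Then $|Eu|\le C\|u\|_{(R)}$.

\begin{lemma}\label{match}
Let $K\subset\overline{B_1}$ and $R\ge8$, and let $B_R\setminus K$ be a John domain. Then
\[
\|u-W^K_{Eu}\|_{H^1(B_2)}\le C(n)R^{-1/2}\|u\|_{(R)}\qquad(u\in X(K^c,B_R)).
\]
\end{lemma}

\begin{proof}
Let $\|u\|_{(R)}=1$ and $e=Eu$. The field $u-h$ minimizes the Dirichlet integral among the solenoidal fields in $H^1_0(B_R)$ that equal $-h$ on $K$. This minimizer depends linearly on $h$. Since $|\nabla h|\le C/R$ on $B_3$, comparison with a solenoidal cut-off shows that $h-e$ contributes at most $C/R$ to the gradient norm.

By orthogonality, the minimizer belonging to $e$ is the competitor closest to $W_e^K-e$. For $|x|\ge2$ we have the usual decay $|W_e^K-e|+|x||\nabla W_e^K|\le C|x|^{2-n}$. Cutting off in $B_R\setminus B_{R/2}$ bounds this distance by $CR^{1-n/2}$. Sobolev's inequality concludes the proof.
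\end{proof}

\begin{proposition}\label{focus}
Let $n\ge3$ and $\eta>0$. There are arbitrarily small $\rho>0$ and smoothly bounded compact sets $K\subset B_1\setminus\overline{B_\rho}$ with connected complement such that $|W^K_{e_n}(0)|\ge\rho^{1-n/2+\eta}$.
\end{proposition}

The obstacle is a thin hollow tree. Holes in its leaves collect the stagnation pressure, which drives a jet through one hole at the root.

\begin{proof}
It suffices to obtain the exponent $1-n/2+C(n)\eta$ for small $\eta$. Fix $b\in(1/4,1/2)$ with $2^{n-2}\ge b^{2-n+\eta}$. We shall choose $\vartheta$ small, $L$ large, $\kappa$ small, $\sigma$ small, and $k$ large, in this order. Constants $C$ depend only on $n$ and $b$. Those implicit in $\ls$ may depend on all parameters except $k$. Put $r=b^k$ and $a=\sqrt\kappa\,r$.

\emph{Step 1: the solid tree.} For $0\le j\le k$, the vertices of generation $j$ are
\[
\Big(\sum_{i=1}^jb^i\epsilon_i,\ b^j,\ 0\Big)\in\R^{n-2}\times\R\times\R,\qquad\epsilon_i\in\{-1,1\}^{n-2}.
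\]
They are $2b^j$-separated. Joining each vertex to its parent by a segment gives a tree $T\subset\{x_n=0\}$ with root $e_{n-1}$ and $2^{(n-2)k}$ leaves. Since $b<1/2$, summing over the generations shows that
\begin{equation}\label{cover}
T\cap B(x,R)\text{ is covered by }C(R/R')^{n-2}\text{ balls of radius }R'\qquad(R'\le R).
\end{equation}
Write $x=(x'',x_n)$. Let $K_0$ be the union of the double cones $\{|x''-y''|+|x_n|\le\kappa y_{n-1}\}$, $y\in T$, and of the closed balls of radius $\sqrt\kappa\,y_{n-1}$ about the root and the leaves $y$.

With a leaf as origin and $\kappa$ small, $K_0^c$ satisfies (J) at all radii $R\ge a$, with $\Lambda=\Lambda(n,b)$. Indeed, let $x\notin K_0$ with $x_n\ge0$. The cone $x+\{v_n>|v''|\}$ misses all double cones and meets at most one of the balls. If that ball has centre $y$, the condition $v\cdot(x-y)\ge0$ avoids it and leaves a subcone of fixed aperture. The case $x_n\le0$ is symmetric. In this way the points of $K_0^c\cap B_R$ reach the planes $|x_n|=3R$. By \eqref{cover}, these planes are joined within $B_{CR}$ by a vertical segment at distance at least $R$ from $K_0$.

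\emph{Step 2: the velocity near a leaf.} Let $W=W_{e_n}^{K_0}$. By reflection symmetry, $W''$ is odd in $x_n$, and the pressure $\pi$ can be taken odd. For a leaf $y$ define
\[
c(R)e_n=\fint_{B(y,R)}W,\qquad g(R)=R\Big(\fint_{B(y,R)}|\nabla W|^2\Big)^{1/2}.
\]
There is $\tau=\tau(n,b)\in(0,\mu)$ such that, for $L$ large and $\kappa$ small depending on $\vartheta$,
\[
R\ge La,\quad c(R)>0,\quad g(R)\le\vartheta c(R)\quad\Longrightarrow\quad g(\tau R)\le\tfrac12\vartheta c(R).
\]
Otherwise, take counterexamples with $L\to\infty$ and $\kappa\to0$, rescale $B(y,R)$ to $B_1$, and divide by $c(R)$. By \eqref{cover}, a subsequence of the obstacles converges locally in Hausdorff distance to a set of locally finite $\mathcal H^{n-2}$-measure. Such a set has zero capacity. Lemma~\ref{compact} gives a strong limit that is a Stokes flow in all of $B_\mu$. It satisfies $g(\tau)\le C\tau\vartheta$, which is a contradiction for small $\tau$.

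In the same situation, Poincar\'e's inequality gives $|c(\tau R)-c(R)|\le C\vartheta c(R)$, so the implication can be iterated. We start at a large radius $R_0(\vartheta)$, using $g(R_0)+|c(R_0)-1|\le CR_0^{1-n/2}$. For $\vartheta$ small we arrive at some $R\in[La,La/\tau]$ with
\[
g(R)\le\vartheta c(R),\qquad r^\eta\ls c(R)\ls r^{-\eta}.
\]

\emph{Step 3: the pressure at a leaf.} The field $U=W(y+a\,\cdot)/c(R)$ satisfies $\|U-e_n\|_{(L)}\le C\vartheta$. As $\kappa\to0$, the rescaled obstacles converge along subsequences to the unit ball together with a ray. Apply Lemma~\ref{compact}, and then Lemma~\ref{match} to the limit on $B_{\mu L}$. For $L$ large and then $\kappa$ small, this gives
\[
\|U-W_{e_n}^{\overline{B_1}}\|_{H^1(B_2)}\le C\vartheta,
\]
uniformly in $k$ and $y$. Both pressures are odd, so away from the ray they are also $C\vartheta$-close in $L^2$. Put $z_y=y-ae_n$ and $P_y=p_nc(R)/a$. Boundary regularity at the smooth point $z_y$ yields
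\begin{equation}\label{pole}
|\nabla W|+|\pi-P_y|\le C\vartheta P_y\quad\text{on }\partial K_0\cap B(z_y,\vartheta a).
\end{equation}
Near the lowest point $z_0$ of the root ball we have $|\nabla W|+|\pi|\ls1$, by (J) and boundary regularity.

The numbers $P_y$ lie in $O(k)$ intervals of the form $[P,(1+\vartheta)P]$. Choose the interval that contains the most, and let $I$ be the corresponding set of leaves. Define $\rho$ by $\rho^n=|I|(\sigma r)^n$, where $\sigma\le\vartheta\sqrt\kappa$. Then
\begin{equation}\label{sizes}
P\gtrsim r^{\eta-1},\qquad r^{2+2\eta}\ls\rho^n\le r^2,\qquad\text{so that}\quad P\rho^{n/2}\gtrsim\rho^{n\eta}.
\end{equation}

\emph{Step 4: the hollow tree.} Let $K_1$ be $\partial K_0$ with the caps $\partial K_0\cap B(z_y,\sigma r)$, $y\in I$, and $C_*=\partial K_0\cap B(z_0,\rho)$ removed. Let $\nu$ be the outer normal of $K_0$. For $v\in\cV(K_1)$ put $Q(v)=\int_{C_*}v\cdot\nu$. This equals the total inflow through the other caps. We claim that for small $\sigma$ and large $k$
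\begin{equation}\label{Q}
\|Q\|_{\cV(K_1)^*}\ge\rho^{n/2}/C.
\end{equation}

Consider two well overlapping balls of radius about $h$ in $K_1^c$, each with a bump function of integral one. By Theorem~\ref{Bog}, the difference of the bumps is the divergence of a field supported in the two balls with gradient norm at most $Ch^{-n/2}$. Summing such fields along a closed chain of balls gives an element of $\cV(K_1)$ that carries unit flux along the chain.

For each $y\in I$ take a chain that enters at $z_y$, follows $T$ to the root, leaves at $z_0$, and returns along $\{x-x_{n-1}e_n:x\in T\}$. Near a cap, let the radii grow geometrically along the normal line on both sides. Let $v$ be the sum over $I$, so that $Q(v)=|I|$. The parts near the caps contribute at most
\[
C|I|^{1/2}(\sigma r)^{-n/2}+C|I|\rho^{-n/2}=2C|I|\rho^{-n/2}
\]
to $\|\nabla v\|_2$. The edges of generation $j$ carry fluxes that are at most $2^{(n-2)(k-j)}$ and sum to $|I|$. They contribute at most $C_\kappa(|I|2^{(n-2)(k-j)}b^{-jn})^{1/2}\le C_\kappa2^{j-k}|I|^{1/2}r^{-n/2}$. For small $\sigma$ the sum over $j$ is at most $|I|\rho^{-n/2}$. This proves \eqref{Q}.

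Let $W_1=W_{e_n}^{K_1}$. Then $W_1-W\in\cV(K_1)$, and for real $v\in\cV(K_1)$
\[
\langle\nabla(W_1-W),\nabla v\rangle=-\langle\nabla W,\nabla v\rangle=\int_{\partial K_0\setminus K_1}(\partial_\nu W-\pi\nu)\cdot v.
\]
As $v$ vanishes on the sphere around each cap, its $L^1$-norm on a cap with centre $z$ and radius $h$ is at most $Ch^{n/2}\|\nabla v\|_{L^2(B(z,2h))}$. By \eqref{pole}, and since $P\to\infty$ as $k\to\infty$, the right-hand side differs from $PQ(v)$ by at most $C\vartheta P\rho^{n/2}\|\nabla v\|_2$. Insert the Riesz representative of $Q$. For $\vartheta$ small, \eqref{Q} and \eqref{sizes} give
\[
\int_{C_*}W_1\cdot\nu=Q(W_1-W)\ge\tfrac12P\|Q\|^2\gtrsim\rho^{n/2+n\eta}.
\]

The trace of $W_1$ is bounded in $L^{2(n-1)/(n-2)}(C_*)$. So the part of $C_*$ within distance $\rho^{1+3n\eta}$ of $K_1$ carries flux $\ls\rho^{n/2+3n\eta/2}$. Hence some point $x_0$ with $\dist(x_0,K_1)\ge\rho^{1+3n\eta}$ satisfies $|W_1(x_0)|\gtrsim\rho^{1-n/2+n\eta}$.

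Finally, let smoothly bounded compact neighbourhoods decrease to $K_1$. By the definition of $\cV(K_1)$, the flows past them converge to $W_1$ in energy, and hence at $x_0$. They vanish on the bounded components of the complement, which we may fill in. Translating $x_0$ to the origin, dilating by a fixed factor, and renaming $\rho$ completes the proof.
\end{proof}

\subsection{A self-similar singularity}

For a similarity $S=\varrho O$, with $0<\varrho<1$ and $O$ orthogonal, put $\cT u=O^{-1}u(S\,\cdot)$. Suppose that $SG=G$ and that Lemma~\ref{compact} applies to the constant sequence $G$. Then $\cT$ acts on $X(G,B_R)$, and some power of it is compact.

\begin{proposition}\label{cone}
Let $d\ge3$ and $\eta>0$. There are a Lipschitz epigraph $\Gamma\subset\R^d$ and a similarity $S=\varrho O$ with $S\Gamma=\Gamma$ and $Oe_d=e_d$ such that $\cT$ is compact on $X(\Gamma,B_1)$ and has an eigenvalue of modulus $\varrho^\lambda$ with $\lambda<\frac{3-d}2+\eta$.
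\end{proposition}

\begin{proof}
Again it suffices to obtain $C(d)\eta$ in place of $\eta$.

\emph{Step 1: iteration in $\R^n$, $n=d-1$.} Let $n\ge3$, and take $K$ and $\rho$ from Proposition~\ref{focus}. Write the matrix $e\mapsto W_e^K(0)$ in polar form as $\rho^{1-n/2}OM$. Then $M$ is symmetric, and $m:=\|M\|$ satisfies $\rho^\eta\le m\le C$. Put
\[
R=\rho^{-5\eta},\qquad\varrho=\rho/R,\qquad K_\infty=\{0\}\cup\bigcup_{k\in\mathbb Z}S^kK,\qquad G=\R^n\setminus K_\infty.
\]
The set $K_+=K_\infty\cap B_R$ is contained in $K\cup B_\varrho$. On $B_{\rho/2}$ we have $|W^K_e|+\rho|\nabla W_e^K|\le C\rho^{1-n/2}|e|$. Cutting off $W_e^K$ in $B_{3\varrho}\setminus B_{2\varrho}$ and using orthogonality, we get
\[
\|W_e^{K_+}-W_e^K\|_{H^1(B_2)}\le CR^{1-n/2}|e|.
\]
Equip $X(G,B_R)$ with the norm $\|\cdot\|_{(R)}$, and set $\cT'=\rho^{n/2-1}\cT$ and $Je=\cT'W_e^{K_+}$. Sobolev's inequality gives $\|\cT'v\|_{(R)}\le C\|v\|_{H^1(B_2)}$. Moreover $E\cT'W_e^K=Me$. With Lemma~\ref{match} we find
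\[
\|J\|+\|E\|\le C,\qquad\|\cT'-JE\|+\|EJ-M\|\le CR^{-1/2}\le C\rho^{\eta/2}m^2,
\]
where $C=C(n)$.

Choose a circle about zero with radius in $(m/2,m)$ and distance at least $m/(4n)$ from the spectrum of $M$. For small $\rho$, the matrix $EJ$, and hence $JE$, has an eigenvalue outside this circle. On the circle, $(z-JE)^{-1}=z^{-1}(1+J(z-EJ)^{-1}E)$ has norm at most $Cm^{-2}$. By continuity of the Riesz projection along the segment from $JE$ to $\cT'$, the operator $\cT'$ has spectrum outside the circle.

So $\cT$ has an eigenvalue $z_0$ with $|z_0|\ge\frac12\rho^{1-n/2+\eta}>\varrho^{(3-d)/2+C\eta}$. Its eigenfunction extends to $\R^n$ by the relation $\cT u=z_0u$. If $n=2$, we take instead $K=\emptyset$, $O=\mathrm{Id}$, $\rho=1/2$, $\varrho=1/16$, $u=e_1$, and $z_0=1$.

\emph{Step 2: Lipschitz approximations of the cylinder.} Extend $O$ to $\R^d$ by $Oe_d=e_d$ and put $\Gamma_\infty=G\times\R$. Then $u_*(x)=(u(x'),0)$ is an eigenfunction of $\cT$ in $X_\infty=X(\Gamma_\infty,B_1)$.

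Let $\phi$ be the nondecreasing function on $[0,\infty)$ with $\phi(\varrho r)=\varrho\phi(r)$ that equals one on $[\rho/2,2]$ and is affine on $[2\varrho,\rho/2]$. For large $j$ define
\[
\psi_j(x')=j\Big(-\phi(|x'|)+2\sum_{k\in\mathbb Z}\varrho^k\big(1-j\dist(S^{-k}x',K)\big)_+\Big),\qquad\Gamma_j=\{x_d>\psi_j(x')\}.
\]
Each $\psi_j$ is Lipschitz, $S\Gamma_j=\Gamma_j$, and $\Gamma_j\to\Gamma_\infty$ with $Z=\emptyset$. Here we use that $\partial\Gamma_\infty$ is smooth off the $x_d$-axis, which has zero capacity.

A horizontal slice of $\Gamma_j$ arises from $G$ as follows. The copies $S^kK$ are thickened by at most $\varrho^k/j$. At nonzero height, those with $k$ greater than some $k_0$ are either deleted or replaced by a single ball about zero of radius at most $\varrho^{k_0}\rho/2$. Since $K$ is smooth with connected complement, all slices satisfy (J) at all radii with a common constant $\Lambda$.

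The slices increase with the height, so the $\Gamma_j$ and $\Gamma_\infty$ also satisfy (J) uniformly. Indeed, from a point in $B_r$, follow the curve in its slice while rising at unit speed. Then rise vertically to the height $(\Lambda+2)r$. From there, move horizontally along the curve that (J) provides at radius $(\Lambda+1)r$ for the slice at height $r$. Replacing $S$ and $z_0$ by powers, we may now assume $\varrho<\mu$. Then $\cT$ is compact on $X_\infty$ and on all $X_j=X(\Gamma_j,B_1)$.

There are $u_j\in X_j$ with $u_j\to u_*$ in $H^1(B_1)$. To see this, approximate a cut-off of $u_*$ by fields $v_j\in H^1_0(\Gamma_j)$. By (J) and Theorem~\ref{Bog}, corrections tending to zero make $v_j$ solenoidal in $B_1$; the mean of the divergence is compensated by a fixed bump outside $B_1$. Let $w_j$ be the projection of $v_j$ onto the closure of $\Cs(\Gamma_j\cap B_1)$ with respect to the Dirichlet integral. Any weak limit $w$ of the $w_j$ is a solenoidal element of $H^1_0(\Gamma_\infty)$ with compact support. Thus $\|\nabla w_j\|_2^2=\langle\nabla v_j,\nabla w_j\rangle\to\langle\nabla u_*,\nabla w\rangle=0$, and we take $u_j=v_j-w_j$.

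\emph{Step 3: the growth persists.} We use a three-ball argument in the manner of Simon~\cite{Si}. Choose $\tau$ slightly smaller than $|z_0|$ such that $\cT$ has no spectrum of modulus $\tau$ on $X_\infty$. Splitting $X_\infty$ into the two corresponding spectral subspaces, we find a power $N=(\cT/\tau)^l$ with
\[
\|Nv\|\le\tfrac14\max\{\|v\|,\|N^2v\|\}\qquad(v\in X_\infty).
\]
For large $j$ this inequality holds on $X_j$ with $\frac12$ in place of $\frac14$. Otherwise Lemma~\ref{compact}, applied to normalized counterexamples, would give $v\in X_\infty$ with $\|v\|\le1$ and $\|Nv\|\ge\frac12\max\{1,\|N^2v\|\}$. For large $j$ we also have $\|Nu_j\|\ge\|u_j\|>0$. By induction, $\|N^iu_j\|$ is nondecreasing in $i$. So $\cT$ has spectral radius at least $\tau$ on $X_j$, and we take $\Gamma=\Gamma_j$.
\end{proof}

\subsection{Failure of the square root estimates}

We have to show that the singularity is visible in $A^{1/2}\varphi$ for some test field $\varphi$. This rests on the anti-locality of square roots, proved for scalar elliptic operators by Masuda~\cite{Ma}.

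\begin{proposition}\label{visible}
Let $\Gamma=\{x_d>\psi(x')\}$ and $\lambda$ be as in Proposition~\ref{cone} with $\eta<1/2$. Let $\Omega=\{|x'|<2,\ \psi(x')<x_d<M\}$ with $M$ large, and let $\lambda_1>\lambda$. Then there are $\varphi\in\Cs(\Omega)$ and $\phi\in\Cs(\Gamma\cap B_1)$ such that the sequence $\varrho^{-k\lambda_1}\langle\cT^kA^{1/2}\varphi,\phi\rangle$, $k\ge0$, is unbounded.
\end{proposition}

\begin{proof}
Since $\lambda<2-d/2$, we may assume $\lambda_1\le2-d/2$. Let $X=X(\Gamma,B_1)$ and choose $0\ne\ell\in X^*$ with $\ell\circ\cT=z\ell$ and $|z|=\varrho^\lambda$.

For $w\in\dom(A)$, let $w_k\in X$ be $\cT^kw$ minus its Dirichlet projection onto the closure of $\Cs(\Gamma\cap B_1)$. By scaling,
\begin{equation}\label{wk}
\|\cT^kw-w_k\|_{H^1(B_1)}+\|w_{k+1}-\cT w_k\|_{H^1(B_1)}\ls\varrho^{k(2-d/2)}\|Aw\|_2.
\end{equation}
Hence $c(w)=\lim_kz^{-k}\ell(w_k)$ exists, and $c(w)=\langle Aw,\Theta\rangle$ for some $\Theta\in L^2_\sigma$. Clearly $c$ vanishes on $\Cs(\Omega)$.

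We have $\Theta\ne0$. Take $u\in X$ with $\ell(u)\ne0$, and $\chi\in C_c^\infty(B_\mu)$ equal to one near zero. Form the solenoidal cut-off $w=\chi u-b$ with $b\in H^2_0(\Omega\setminus S^k\overline\Omega)$ and $k$ large. Then $w\in\dom(A)$ and $w=u$ near zero, so $c(w)=\ell(u)$.

A field in $X$ that is orthogonal to $\Cs(\Gamma\cap B_1)$ is curl free and solenoidal in $B_1$ and vanishes on an open set. It is therefore zero. Since $\cT$ is compact, there are finitely many $\phi_i\in\Cs(\Gamma\cap B_1)$ with
\[
\|\cT u\|\le\tfrac12\varrho^{\lambda_1}\|u\|+\sum_i|\langle u,\phi_i\rangle|\qquad(u\in X).
\]
Suppose the proposition is false, and let $w=A^{1/2}\varphi\in\dom(A)$. With \eqref{wk} we get $\|w_{k+1}\|\le\frac12\varrho^{\lambda_1}\|w_k\|+C\varrho^{k\lambda_1}$. So $\|w_k\|\ls\varrho^{k\lambda_1}$ and $c(w)=0$. Consequently,
\begin{equation}\label{anti}
\langle A\varphi,\Theta\rangle=\langle A^{3/2}\varphi,\Theta\rangle=0\qquad(\varphi\in\Cs(\Omega)).
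\end{equation}

Put $Y(y)=e^{-yA^{1/2}}\Theta$ for $y>0$ and $Y(y)=0$ for $y\le0$. By \eqref{anti}, the function $y\mapsto\langle\Delta\varphi,Y(y)\rangle$ is $C^1$ on $\R$. Its second distributional derivative is $-\langle\Delta^2\varphi,Y(y)\rangle$. Taking $\varphi=(\partial_j\xi)e_i-(\partial_i\xi)e_j$ with $\xi\in C_c^\infty(\Omega)$, we see that the distribution $\curl_x\Delta_xY$ is harmonic in $\Omega\times\R$. It vanishes for $y<0$, and hence everywhere. Thus $AY(1)\in V$ is curl free, which forces $AY(1)=0$ and $\Theta=0$. This is a contradiction.
\end{proof}

\begin{proof}[\upshape\bfseries Proof of Theorem~\ref{sharp}]
Let $\Omega$, $\varphi$, and $\phi$ be as in Proposition~\ref{visible}. Put $w=A^{1/2}\varphi$, $r=\varrho^k$, and $\phi_k=\cT^{-k}\phi$, so that $\langle\cT^kw,\phi\rangle=r^{-d}\langle w,\phi_k\rangle$. Each inequality implies that this quantity is $O(r^{\lambda_1})$, with $\lambda_1$ as follows.
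\begin{itemize}
\item \Ri p with $p>2$ gives $w=-A^{-1/2}\Delta\varphi\in W^{1,p}_0(\Omega)$. Poincar\'e's inequality on $B_r$ yields $\lambda_1=1-d/p$.
\item \RR p with $p>2$ gives $w\in L^p$, so $\lambda_1=-d/p$.
\item \Ri p with $p<2$ gives $|\langle w,\phi_k\rangle|=|\langle\nabla\varphi,\nabla A^{-1/2}\phi_k\rangle|\ls r^{d/p}$, so $\lambda_1=d/p-d$.
\item \RR p with $p<2$ gives $|\langle w,\phi_k\rangle|=|\langle\varphi,A^{1/2}\phi_k\rangle|\ls r^{d/p-1}$, so $\lambda_1=d/p-d-1$.
\end{itemize}
These values exceed $(3-d)/2$ precisely if $p>\frac{2d}{d-1}$, $p>\frac{2d}{d-3}$, $p<\frac{2d}{d+3}$, and $p<\frac{2d}{d+5}$, respectively. Choosing $\eta<\lambda_1-(3-d)/2$ at the outset, we contradict Proposition~\ref{visible}.

It remains to disprove \RR p for $p<3/2$. By interpolation with \RR2 we may assume $p>4/3$. Take $\Omega_0\subset\R^3$ on which the Helmholtz projection $\IP_0$ is not $L^p$-bounded. Let $\Omega=\Omega_0$ if $d=3$, let $\Omega=\Omega_0\times(1,2)$ if $d=4$, and let $\Omega=\Omega_0\times\{y\in\R^{d-3}:1<|y|<2\}$ if $d\ge5$. In the last case, consider only fields that are equivariant under the orthogonal group of $\R^{d-3}$.

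In Step~1 of the proof of Proposition~\ref{core}, the upper bound on $q$ enters only through Sobolev's inequality for $|w_t|$ and $|R_t\dv F|$. For equivariant $F$ these functions depend on at most four variables. So that step applies with $s=2$, $r=4$, and $q=p'<4$. By duality and averaging over the group, $\nabla A^{-1/2}\IP$ is $L^p$-bounded on equivariant fields. If \RR p held, \eqref{helm} would show that $\IP$ is $L^p$-bounded on these fields. But $\IP(g,0)=(\IP_0g,0)$ for every field $g$ on $\Omega_0$, a contradiction.

Finally, \Ka p implies both \Ri p and \RR p, as noted in the proof of Proposition~\ref{criteria}.
\end{proof}

\end{document}
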